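\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{mathrsfs}
\usepackage{enumitem}
\setlist[enumerate]{leftmargin=*}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\wrt}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\chr}{\mathbf{1}}
\newcommand{\opA}{\mathscr{A}}
\newcommand{\opF}{\mathscr{F}}
\newcommand{\opH}{\mathscr{H}}
\newcommand{\opI}{\mathscr{I}}
\newcommand{\opL}{\mathscr{L}}
\newcommand{\opP}{\mathscr{P}}
\newcommand{\CAT}{\mathrm{CAT}(-1)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
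\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Brownian characterisation of ergodic geodesic flows]{Brownian characterisation of ergodic geodesic flows \\ on negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a complete Riemannian manifold with pinched negative curvature, whose curvature tensor has bounded covariant derivative. We prove that the geodesic flow of $M$ is ergodic for the Liouville measure if and only if Brownian motion on $M$ is recurrent. This extends the theorem of Hopf, Tsuji and Sullivan to variable curvature, and follows from a two-sided comparison between the occupation times of geodesics and of Brownian paths. The main tool is a symmetric version, on $\CAT$ spaces, of a decomposition due to Uchiyama and localised by Martini, Meda and Vallarino. It also shows that the Patterson--Sullivan measure of any group of divergence type is stationary for a symmetric random walk with an explicit Green function.
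\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

E.~Hopf, M.~Tsuji and D.~Sullivan \cite{Ho,Ts,S1,S2} showed that, on a complete connected manifold $M$ of constant negative curvature,
\begin{equation}\label{eq:HTS}
\begin{split}
\text{the geodesic flow is ergodic}
&\iff \text{the geodesic flow is conservative}\\
&\iff \text{Brownian motion is recurrent}.
\end{split}
\end{equation}
The first two conditions refer to the Liouville measure on the unit tangent bundle, which is infinite when $M$ has infinite volume.

The third condition is what makes \eqref{eq:HTS} easy to apply (see \cite{GLLN} for a recent instance). Recurrence of Brownian motion is unaffected by bi-Lipschitz changes of the metric, and can be tested by means of volume growth, capacities or isoperimetric inequalities \cite{Gr}. All three conditions make sense on any complete manifold, so one is led to ask whether \eqref{eq:HTS} really depends on the curvature being constant.

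The classical proof does. Let $J(x,y)$ be the volume density in polar coordinates on the universal cover $X$ of $M$. The probability that a random geodesic issuing from $x$ passes near $y$ is about $1/J(x,y)$, and in hyperbolic space this happens to be comparable with the Green function at large distances. In variable curvature there is no such relation. If $X$ covers a closed surface of nonconstant negative curvature, then the distributions at infinity of geodesics and of Brownian paths are mutually singular \cite{Kat}.

Several parts of \eqref{eq:HTS} have nevertheless been extended. V.~Kaimanovich \cite{Kai} proved that recurrence of Brownian motion is equivalent to ergodicity of the geodesic flow for the \emph{harmonic} invariant measure, which is built from Brownian motion and is in general singular with respect to the Liouville measure. For Bowen--Margulis--Sullivan measures \cite{Y,Ro} and for Gibbs measures \cite{PPS}, ergodicity is equivalent to the divergence of a Poincar\'e series, but these results do not relate the series to Brownian motion. Geometric criteria are available for regular covers of a compact base, where symbolic dynamics applies. Abelian covers were treated by M.~Rees \cite{Re} and Y.~Guivarc'h \cite{Gu}; general deck groups have, to our knowledge, been treated by J.~Jaerisch, E.~Rocha and M.~Stadlbauer through group extensions of Gibbs--Markov maps. We know of no proof of either implication between Brownian recurrence and ergodicity of the Liouville measure on a general manifold of variable curvature.

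In this paper we prove that \eqref{eq:HTS} holds whenever $M$ has pinched negative curvature and its curvature tensor has bounded covariant derivative (Theorem~\ref{t:HTS}). These are the usual hypotheses under which the geodesic flow is known to be ergodic in finite volume. We assume nothing about the topology, the injectivity radius or the symmetries of $M$. It follows, for example, that ergodicity is a bi-Lipschitz invariant within this class of manifolds, and that it holds whenever the volume of balls grows at most quadratically.

We deduce \eqref{eq:HTS} from a quantitative statement. Let $\opL$ be the nonnegative Laplace--Beltrami operator and $\opH_t=\e^{-t\opL}$ the heat semigroup, and let $\opA_t\phi(x)$ be the mean of $\phi$ over the endpoints of the geodesics of length $t$ issuing from $x$. Theorem~\ref{t:occupation} asserts that
\begin{equation}\label{eq:occupation}
\|\phi\|_2^2+\int_0^T\ip{\phi}{\opA_t\phi}\wrt t
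\asymp
\|\phi\|_2^2+\int_0^T\ip{\phi}{\opH_t\phi}\wrt t
\end{equation}
for all nonnegative $\phi\in L^2(M)$ and all $T\in(0,\infty]$, with constants depending only on the dimension and the curvature bounds. When $\phi$ is the indicator of a set, \eqref{eq:occupation} compares the mean times spent in the set by a geodesic and by a Brownian path started at a random point of it. A further consequence (Theorem~\ref{t:escape}) is that
\begin{equation}\label{eq:escape}
\lambda_0(M)\asymp\min\{\theta(M),1\},
\end{equation}
where $\lambda_0(M)$ is the bottom of the spectrum of $\opL$ and $\theta(M)$ is the exponential escape rate of the geodesic flow. In dimension $n$ and curvature $-1$ we have $\theta(M)=n-1-\delta$, where $\delta$ is the critical exponent. Thus \eqref{eq:escape} is a substitute for the Elstrodt--Patterson--Sullivan formula $\lambda_0(M)=\delta(n-1-\delta)$, valid for $\delta\geq(n-1)/2$ \cite{S3}. For regular covers of closed manifolds, the vanishing of each side is known to be governed by amenability; see \cite{Br,DS}.

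Our strategy is to show that $1/J$ is comparable with the Green function of some \emph{other} reversible Markov chain, whose jumps have exponential tails. The Dirichlet form of such a chain can be compared with that of Brownian motion, even though the two Green functions on $X$ cannot. The difficulty is that $1/J$ satisfies no useful equation: all we have are size and H\"older estimates.

The same difficulty arises in the theory of Hardy spaces. A.~Martini, S.~Meda and M.~Vallarino \cite[Section~3]{MMV}, localising an argument of A.~Uchiyama \cite{U}, expand a H\"older cutoff in terms of nonnegative kernels that are subject only to an upper bound, a lower bound and a H\"older condition. At each scale they subtract a small multiple of the kernels from the current remainder. Since the remainder is made to decay more slowly than the H\"older gain between scales, it stays almost constant at the current scale, relative to its size, and the process can continue. This is the idea on which the present paper rests. A related greedy procedure was used on boundaries of hyperbolic spaces by C.~Connell and R.~Muchnik \cite{CM}.

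These constructions do not provide the reversibility that we need. To obtain it, we let a point $x\in X$ stand for both the centre and the scale of a kernel, and we take as its coefficient a small constant times \emph{the remainder at $x$}. If $F$ is a suitable regularisation of $1/J$ and $a$ is a base point, the decomposition of the function $1$ becomes
\[
1=\eps\int_X r(a,x)\,\frac{F(a,x)F(x,p)}{F(a,p)}\wrt m(x)+r(a,p).
\]
This is a linear equation, and its solution $r$ is symmetric. The mechanism of \cite{U,MMV} shows that $r$ is positive and decays exponentially. Then $\eps rF$ is, up to conjugation by a positive function, the transition kernel we are looking for. The argument is given in Section~\ref{s:interlude} for an arbitrary proper $\CAT$ space, and is applied to manifolds in Section~\ref{s:brownian}.

In Section~\ref{s:groups} we apply the same result to a nonelementary discrete group $\Gamma$ of divergence type, with critical exponent $\delta$. We find a \emph{symmetric} probability measure $\mu$ on $\Gamma$ such that
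\begin{equation}\label{eq:exact}
\sum_{k\geq1}\mu^{*k}(\gamma)=\eps\,\e^{-\delta d(o,\gamma o)}\qquad\forall\gamma\in\Gamma,
\end{equation}
and for which the Patterson--Sullivan measure is stationary. For lattices in rank one symmetric spaces, symmetric measures with the latter property come from the discretisation of Brownian motion \cite{LS,BL}. The measures constructed in \cite{CM}, and with exponential moments in the appendix to \cite{LNP}, need not be symmetric.

\medskip

We do not address finitely supported random walks, for which one expects singular harmonic measures instead (see \cite{KT}). Nor do we know whether \eqref{eq:HTS} survives without the bound on the derivative of the curvature, which enters only in the proof of Lemma~\ref{l:kernel}.

\medskip

The letters $C$ and $c$ denote positive constants whose values may change from line to line, and $u\asymp v$ means that $cv\leq u\leq Cv$. All functions are real-valued.

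\section{Background on geodesic flows}\label{s:background}

Let $M$ be a complete connected Riemannian manifold of dimension $n\geq2$. In this section and in Section~\ref{s:brownian} we assume that, for some $b\geq1$,
\begin{enumerate}[label=(\Alph*)]
\item\label{A} the sectional curvatures of $M$ lie in $[-b^2,-1]$;
\item\label{B} the covariant derivative of the curvature tensor has norm at most $b$.
\end{enumerate}
In these two sections, constants depend only on $n$ and $b$ unless we say otherwise.

We write $M=\Gamma\backslash X$, where $X$ is the universal cover, and fix $o\in X$. Functions on $M$ are identified with $\Gamma$-invariant functions on $X$. On both manifolds $d$ is the distance and $m$ the Riemannian measure, while $\ip{\cdot}{\cdot}$ and $\|\cdot\|_2$ refer to $L^2(M)$. Let $SM$ and $SX$ be the unit tangent bundles, $\pi$ the projection to the base, $g_t$ the geodesic flow, and $\lambda_x$ the uniform probability measure on the fibre over $x$. The flow preserves the Liouville measure $\mathrm{d}\Lambda=\mathrm{d}\lambda_x\wrt m(x)$, so the operators
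\[
\opA_t\phi(x)=\int\phi(\pi g_tv)\wrt\lambda_x(v)
\]
are contractions on $L^2(M)$. We define $J(x,y)$, for distinct $x,y\in X$, by the formula
\begin{equation}\label{eq:polar}
\int_Xf\wrt m=\int_0^\infty\!\!\int f(\pi g_tv)\,J(x,\pi g_tv)\wrt\lambda_x(v)\wrt t.
\end{equation}
The constancy of the Wronskian of Jacobi fields gives the classical identity $J(x,y)=J(y,x)$. By \ref{A}, the volume of a ball of given radius in $X$ is bounded above and below independently of its centre.

We recall three standard properties of $\CAT$ spaces, and in particular of $X$ (see \cite{BH} for background). Here $[x,y]$ is the geodesic segment from $x$ to $y$, the Gromov product is $(x|y)_p=\frac12(d(x,p)+d(y,p)-d(x,y))$, and $L_0$ is a universal constant.
\begin{enumerate}[label=(\alph*)]
\item\label{thin} We have $(x|y)_p\leq d(p,[x,y])\leq(x|y)_p+L_0$ and
\[
(x|y)_p\geq\min\{(x|z)_p,(y|z)_p\}-L_0.
\]
The point of $[p,x]$ at distance $(x|y)_p$ from $p$ lies within $L_0$ of both $[p,y]$ and $[x,y]$.
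\item\label{convex} Balls are convex, and the distance from a segment is convex along geodesics.
\item\label{contract} A segment that passes within $L$ of two points $p$ and $y$ passes within $C_L\,\e^{-d(p,y)/2}$ of the midpoint of $[p,y]$.
\end{enumerate}

It is convenient to replace $1/J$ by a kernel that is exactly multiplicative along geodesics. The ingredients of the next lemma are well known (cf.\ \cite[Chapters~3 and~7]{PPS}).

\begin{lemma}\label{l:kernel}
There exist constants $A\geq1$ and $\alpha\in(0,1]$, and a symmetric $\Gamma$-invariant function $F:X\times X\to(0,1]$, such that
\begin{align}
F(x,y)&=F(x,z)F(z,y)&&\text{if }z\in[x,y],\label{eq:mult}\\
|\log F(x,y)-\log F(x,z)|&\leq A\,d(y,z)^\alpha&&\text{if }d(y,z)\leq1,\label{eq:holder}\\
\int_XF(x,y)^2\,\e^{d(x,y)/2}\wrt m(y)&\leq A&&\text{for all }x\in X.\label{eq:margin}
\end{align}
Moreover $FJ\leq C$ everywhere, and $FJ\geq c$ where $d\geq1$.
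\end{lemma}

\begin{proof}
For $v\in SX$, let $U(v)$ be the shape operator of the horosphere with outer normal $v$. Let $V(t)$ be the shape operator at $\pi g_tv$ of the sphere of centre $\pi v$ and radius $t$. In a parallel orthonormal frame, both $U(g_tv)$ and $V(t)$ solve the Riccati equation $U'+U^2+R=0$, where $R$ is the curvature matrix along the geodesic. By \ref{A}, $1\leq U\leq b$ and $1\leq V(t)\leq b\coth(bt)$.

Suppose that $U_1,U_2\geq1$ are symmetric solutions on $[t_0,t_1]$ of Riccati equations with curvature matrices $R_1,R_2$. Their difference $W$ satisfies $W'=-U_1W-WU_2-(R_1-R_2)$. Differentiating its Hilbert--Schmidt norm, we obtain
\begin{equation}\label{eq:riccati}
|W(t_1)|\leq\e^{-2(t_1-t_0)}|W(t_0)|+\sup_{[t_0,t_1]}|R_1-R_2|.
\end{equation}
In particular $|V(t)-U(g_tv)|\leq C\e^{-2t}$ for $t\geq1$. Since $\tr V(t)$ is the derivative of $\log J(\pi v,\pi g_tv)$, it follows that
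\begin{equation}\label{eq:logJ}
\Bigl|\log J(\pi v,\pi g_Tv)-\int_0^T\tr U(g_tv)\wrt t\Bigr|\leq C\qquad\forall T\geq1.
\end{equation}
Set $\Phi(v)=\frac12(\tr U(v)+\tr U(-v))$ and, for $T\geq0$,
\[
F(\pi v,\pi g_Tv)=\exp\Bigl(-\int_0^T\Phi(g_tv)\wrt t\Bigr).
\]
Then $F$ is symmetric and $\Gamma$-invariant, it satisfies \eqref{eq:mult}, and $F\leq\e^{-d}$. Averaging \eqref{eq:logJ} over the two orientations of a segment, and using the symmetry of $J$, gives $FJ\asymp1$ where $d\geq1$. Where $d\leq1$ both factors are bounded. Now \eqref{eq:margin} follows from \eqref{eq:polar}.

To prove \eqref{eq:holder}, we first check that $\Phi$ is H\"older continuous. By \ref{A}, the time $t$ map of the frame flow has Lipschitz constant at most $\e^{C|t|}$. By \ref{A} and \ref{B}, the components of the curvature are Lipschitz functions on the orthonormal frame bundle. If $v,w\in SX$ are at Sasaki distance $\rho\leq1$, then \eqref{eq:riccati} on $[-T,0]$ therefore gives
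\[
|\tr U(v)-\tr U(w)|\leq C(\e^{-2T}+\rho\,\e^{CT}).
\]
Choosing $T$ so that $\e^{CT}=\rho^{-1/2}$, we see that the bounded function $\Phi$ is uniformly $\beta$-H\"older for some $\beta\in(0,1]$.

Now let $\rho=d(y,z)\leq1$. We may assume that $\ell=d(x,y)\leq d(x,z)$. If $\ell\leq\rho^{1/2}$, then both logarithms in \eqref{eq:holder} are $O(\rho^{1/2})$. Otherwise, let $v$ and $w$ be the directions of $y$ and $z$ at $x$. Comparison with the hyperbolic plane gives $d(\pi g_tv,\pi g_tw)\leq C\rho\,\e^{t-\ell}$ for $t\in[0,\ell]$. Use this at the ends of a subinterval of $[0,\ell]$ of length $\rho^{1/2}$ containing $t$. As the curvature is bounded, we find that $g_tv$ and $g_tw$ are at distance at most $C\rho^{1/2}\e^{t-\ell}$. Hence the left-hand side of \eqref{eq:holder} is at most
\[
C\rho+C\int_0^\ell\rho^{\beta/2}\e^{\beta(t-\ell)}\wrt t\leq C\rho^{\beta/2}.\qedhere
\]
\end{proof}

Moving $z$ to the nearest point of $[x,y]$ in steps of length at most $1$, we deduce from \eqref{eq:mult} and \eqref{eq:holder} that
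\begin{equation}\label{eq:quasi}
\Bigl|\log\frac{F(x,z)F(z,y)}{F(x,y)}\Bigr|\leq2A(\rho+\rho^\alpha)\qquad\text{if }d(z,[x,y])\leq\rho.
\end{equation}

For $s\in\RR$ we set $F_s=\e^{-sd}F$ and
\[
\opF_s\phi(x)=\int_XF_s(x,y)\,\phi(y)\wrt m(y).
\]
This operator acts on nonnegative functions on $M$, where it has the symmetric kernel $\sum_{\gamma\in\Gamma}F_s(x,\gamma y)$. By \eqref{eq:polar} and Lemma~\ref{l:kernel},
\begin{equation}\label{eq:FA}
\|\phi\|_2^2+\ip{\phi}{\opF_s\phi}\asymp\|\phi\|_2^2+\int_0^\infty\e^{-st}\ip{\phi}{\opA_t\phi}\wrt t
\end{equation}
for all $s\in[0,1]$ and nonnegative $\phi\in L^2(M)$. A nonzero nonnegative $\phi\in C_c(M)$ is the sum of the $\Gamma$-translates of a nonnegative function in $C_c(X)$. For such $\phi$ and any $s\in\RR$, \eqref{eq:holder} thus shows that
\begin{equation}\label{eq:series}
\ip{\phi}{\opF_s\phi}<\infty\iff\sum_{\gamma\in\Gamma}F_s(o,\gamma o)<\infty.
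\end{equation}

The following is the purely dynamical half of \eqref{eq:HTS}. We include a proof, which follows the classical arguments of \cite{Ho,S1,Kai}.

\begin{proposition}\label{p:hopf}
Let $\phi\in C_c(M)$ be nonnegative and nonzero. If $\int_0^\infty\ip{\phi}{\opA_t\phi}\wrt t$ is infinite, then the geodesic flow on $(SM,\Lambda)$ is conservative and ergodic. Otherwise it is completely dissipative and not ergodic.
\end{proposition}

\begin{proof}
In this proof constants may also depend on $\Gamma$ and $o$. By \eqref{eq:FA} and \eqref{eq:series}, the integral is finite if and only if $\sum_\gamma F(o,\gamma o)$ is, whatever the choice of $\phi$. In that case almost every orbit spends a finite time in each compact set, so the flow is completely dissipative. It is then not ergodic, because single orbits are null. From now on we suppose that the series diverges.

\emph{Step 1: product structure.} Let $\partial^2X$ be the set of pairs of distinct points at infinity, that is, of oriented geodesics. On $SX\cong\partial^2X\times\RR$ the Liouville measure is the product of a Radon measure $\omega$ and Lebesgue measure. Regard $\lambda_o$ as a measure on $\partial X$. We claim that $\omega$ is equivalent to $\lambda_o\otimes\lambda_o$.

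A geodesic that meets the ball $B(o,T)$ enters it at a point $x$ and leaves it at a point $y$, making angles $\vartheta_x$ and $\vartheta_y$ with the normal lines. Let $\xi,\zeta\in\partial X$ be the endpoints of the rays from $o$ through $x$ and $y$, and let $\omega_T$ be the distribution of $(\xi,\zeta)$ under $\omega$. If $\mathrm{d}S$ is the area element of the sphere and $v$ is the velocity at $x$, then
\[
\mathrm{d}\omega=\cos\vartheta_x\wrt\lambda_x(v)\wrt S(x),\qquad
\cos\vartheta_y\wrt S(y)=J(x,y)\wrt\lambda_x(v),
\]
and $\mathrm{d}S(x)=J(o,x)\wrt\lambda_o(\xi)$. So the density of $\omega_T$ with respect to $\lambda_o\otimes\lambda_o$ is
\[
\cos\vartheta_x\cos\vartheta_y\,\frac{J(o,x)J(o,y)}{J(x,y)}.
\]
When $(\xi,\zeta)$ ranges over a compact subset of $\partial^2X$, the distance $d(o,[x,y])$ is bounded independently of $T$. By Lemma~\ref{l:kernel} and \eqref{eq:quasi}, the density then lies between two positive constants for all large $T$. Since $\omega_T\to\omega$ vaguely, by dominated convergence, the claim follows.

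\emph{Step 2: returning rays.} Let $O_\gamma$ be the set of $\xi\in\partial X$ such that the ray $[o,\xi)$ meets $B(\gamma o,1)$. Such a ray spends time at most $2$ in that ball and at least $1$ in $B(\gamma o,2)$. Hence $\lambda_o(O_\gamma)\asymp F(o,\gamma o)$, by \eqref{eq:polar} and Lemma~\ref{l:kernel}. Set
\[
N_T=\sum_{d(o,\gamma o)\leq T}\chr_{O_\gamma},\qquad \Sigma(T)=\int N_T\wrt\lambda_o.
\]
Then $\Sigma(T)\to\infty$. Also $\Sigma(T+3)\leq\Sigma(T)+C$, because $N_{T+3}-N_T$ is uniformly bounded by discreteness. Suppose that two sets $O_\gamma$ and $O_{\gamma'}$ occurring in $N_T$ intersect. Then $d(\gamma o,\gamma'o)\leq T+3$ and, possibly after exchanging $\gamma$ and $\gamma'$, $d(\gamma o,[o,\gamma'o])\leq2$. By \eqref{eq:quasi},
\[
\lambda_o(O_\gamma\cap O_{\gamma'})\leq CF(o,\gamma'o)\leq CF(o,\gamma o)F(o,\gamma^{-1}\gamma'o).
\]
Therefore $\int N_T^2\wrt\lambda_o\leq C\,\Sigma(T)\Sigma(T+3)$. The Paley--Zygmund inequality now shows that $N_T\to\infty$ on a set of positive $\lambda_o$-measure.

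\emph{Step 3: Hopf's argument.} The weight $\varrho(v)=\exp(-nb\,d(\pi v,\Gamma o))$ is positive and integrable on $SM$, and its logarithm is Lipschitz. Up to null sets, the conservative part of the flow is the set where $\int_0^\infty\varrho(g_tv)\wrt t=\infty$, and it is also the set where $\int_{-\infty}^0\varrho(g_tv)\wrt t=\infty$ (see \cite[Chapter~1]{Aa}). These conditions say that the forward, respectively backward, endpoint of a lift of $v$ belongs to a certain set $Z\subseteq\partial X$. By Step~1, $\lambda_o(Z)(1-\lambda_o(Z))=0$, and by Step~2, $\lambda_o(Z)>0$. So the flow is conservative.

Let $f\in C_c(SM)$. By the ratio ergodic theorem, the quotient
\[
\int_0^T(f\varrho)(g_tv)\wrt t\Big/\int_0^T\varrho(g_tv)\wrt t
\]
converges almost everywhere, both as $T\to\infty$ and as $T\to-\infty$, to the conditional expectation of $f$ on the invariant sets with respect to $\varrho\Lambda$. Two orbits with the same forward endpoint in $Z$ are asymptotic after a time shift, so the first limit depends only on the forward endpoint. Likewise the second depends only on the backward endpoint. By Step~1 and Fubini's theorem, they are constant almost everywhere. Hence the flow is ergodic.
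\end{proof}

\section{Interlude: A result on \texorpdfstring{$\CAT$}{CAT(-1)} spaces}\label{s:interlude}

The construction in this section uses neither a smooth structure nor a group action. Accordingly, $X$ now denotes any proper $\CAT$ space and $m$ any Radon measure on it. For nonnegative kernels on $X\times X$ we write
\[
G*H(x,y)=\int_XG(x,z)H(z,y)\wrt m(z).
\]

\begin{definition}\label{d:kernel}
Let $A\geq1$ and $\alpha\in(0,1]$. A \emph{multiplicative kernel} with parameters $A$ and $\alpha$ is a symmetric function $F:X\times X\to(0,\infty)$ that satisfies \eqref{eq:mult}, \eqref{eq:holder} and
\begin{equation}\label{eq:square}
\int_XF(x,y)^2\wrt m(y)\leq A\qquad\forall x\in X.
\end{equation}
\end{definition}

Such a kernel is continuous, equals $1$ on the diagonal, and satisfies \eqref{eq:quasi} and $F*F\leq A$. In this section constants depend only on $A$ and $\alpha$, unless we say otherwise, and we set $\eta=\alpha/4$.

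Our aim is to prove that a small multiple of a multiplicative kernel is the Green function of a positive symmetric kernel.

\begin{theorem}\label{t:green}
Let $F$ be a multiplicative kernel. There exist $\eps\in(0,1)$, depending only on $A$ and $\alpha$, and a symmetric Borel function $P:X\times X\to(0,\infty)$, invariant under all isometries that preserve $F$ and $m$, such that the following hold.
\begin{enumerate}[label=(\roman*)]
\item\label{g:identity} $\eps F=P+\eps P*F$ and $\eps F=\sum_{k\geq1}P^{*k}$.
\item\label{g:lower} $P\geq c\,\e^{-d}F$.
\item\label{g:upper} Let $L,v>0$. If every open ball of radius $L$ centred on $[x,y]$ has measure at least $v$, then
\[
P(x,y)\leq2\,\e^{-\kappa d(x,y)}F(x,y),
\]
where $\kappa>0$ depends only on $A$, $\alpha$, $L$ and $v$.
\end{enumerate}
\end{theorem}

\begin{remark}
The uniformity of the constants matters in Section~\ref{s:brownian}, where the theorem is applied to all the kernels $F_s$ with $0<s\leq1$ at once.
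\end{remark}

The theorem comes from a decomposition of the constant function $1$ in terms of the kernels
\[
K_a(x,p)=\frac{F(a,x)F(x,p)}{F(a,p)}.
\]
If $X$ is the hyperbolic ball of dimension $n$ with centre $a$ and $F=\e^{-(n-1)d}$, then the boundary value of $K_a(x,\cdot)$ is the hyperbolic Poisson kernel at $x$ divided by its maximum. It is a bump of width about $\e^{-d(a,x)}$, and it plays the part of the approximations of the identity in \cite{U,MMV}.

\begin{proposition}\label{p:decomposition}
Let $F$ be a multiplicative kernel. There exist $\eps\in(0,1)$, depending only on $A$ and $\alpha$, and a symmetric Borel function $r:X\times X\to(0,1]$, invariant under all isometries that preserve $F$ and $m$, such that
\begin{equation}\label{eq:decomposition}
1=\eps\int_Xr(a,x)K_a(x,p)\wrt m(x)+r(a,p)
\end{equation}
and $r(a,p)\geq c\,\e^{-d(a,p)}$ for all $a,p\in X$. Moreover, if $p\in[a,q]$ and $N$ is the $L$-neighbourhood of $[p,q]$, then
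\begin{equation}\label{eq:decay}
m(N)\,r(a,q)\leq C_L\,r(a,p),
\end{equation}
where $C_L$ depends only on $A$, $\alpha$ and $L$.
\end{proposition}

The proposition is proved in Section~\ref{ss:proof}. We first explain how it gives the theorem.

\begin{proof}[Proof of Theorem~\ref{t:green}]
Set $P=\eps rF$. Part \ref{g:lower} is immediate, and multiplying \eqref{eq:decomposition} by $\eps F(a,p)$ gives the first identity in \ref{g:identity}. By iteration,
\[
\eps F=\sum_{k=1}^jP^{*k}+\eps P^{*j}*F.
\]
Thus $P^{*j}*F$ decreases to a kernel $h$ with $0\leq h\leq F$, and $P*h=h$ by dominated convergence. By symmetry we also have $\eps F=P+\eps F*P$, whence $\eps F*h=h+\eps F*h$. Since $F*h\leq A$, we conclude that $h=0$. This proves \ref{g:identity}.

Under the hypothesis of \ref{g:upper}, the $L$-neighbourhood of a subsegment of $[x,y]$ of length $\ell$ has measure at least $v\ell/(2L)$. Take $\ell=4LC_L/v$. By \eqref{eq:decay}, the value of $r(x,\cdot)$ at the far end of such a subsegment is at most half its value at the near end. As $r\leq1$, we obtain $r(x,y)\leq2^{-\lfloor d(x,y)/\ell\rfloor}$.
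\end{proof}

\subsection{Proof of the decomposition}\label{ss:proof}

We begin with the counterparts of the upper bound, the lower bound and the H\"older condition imposed on the kernels in \cite{U,MMV}.

\begin{lemma}\label{l:K}
Let $a,x,p,q\in X$.
\begin{enumerate}[label=(\roman*)]
\item\label{K:upper} If $j$ is the integer part of $(a|x)_p$, and $p_j$ is the point of $[p,a]$ at distance $j$ from $p$, then $K_a(x,p)\leq CF(p_j,x)^2$.
\item\label{K:lower} If $d(x,[a,p])\leq L$, then $K_a(x,p)\geq\e^{-2A(L+L^\alpha)}$.
\item\label{K:holder} If $d(p,[a,q])\leq1$, then
\[
K_a(x,p)-K_a(x,q)\leq C\,\e^{-2\eta(a|x)_p}K_a(x,p).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By property \ref{thin} of Section~\ref{s:background}, $p_j$ lies within $L_0+1$ of $[a,x]$ and of $[x,p]$. So \eqref{eq:quasi} gives
\[
F(a,x)F(x,p)\leq CF(a,p_j)F(p_j,x)^2F(p_j,p)=CF(a,p)F(p_j,x)^2,
\]
which is \ref{K:upper}. Part \ref{K:lower} is contained in \eqref{eq:quasi}.

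For \ref{K:holder}, write $T=(a|x)_p$. Since $K_a$ is positive, we may assume that $T>1+L_0$. Let $y$ be the point of $[p,a]$ at distance $T$ from $p$. We claim that each of the segments $[a,p]$, $[a,q]$, $[x,p]$ and $[x,q]$ passes within $1+3L_0$ of both $p$ and $y$. This is trivial for the first, and follows from \ref{convex} for the second and from \ref{thin} for the third. As for the fourth, \ref{thin} gives
\[
1\geq(a|q)_p\geq\min\{T,(x|q)_p\}-L_0.
\]
Hence $(x|q)_p\leq1+L_0$ and $d(p,[x,q])\leq1+2L_0$. By \ref{convex}, all of $[x,p]$ lies within $1+2L_0$ of $[x,q]$, and the claim follows.

By \ref{contract}, the four segments pass within $C\e^{-T/2}$ of the midpoint $z$ of $[p,y]$. Apply \eqref{eq:quasi}, with this point $z$, to each factor in
\[
\frac{K_a(x,q)}{K_a(x,p)}=\frac{F(x,q)F(a,p)}{F(a,q)F(x,p)}.
\]
The terms containing $z$ cancel, so the ratio is at least $\exp(-C\e^{-\alpha T/2})\geq1-C\e^{-2\eta T}$.
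\end{proof}

Let $Y$ be either a closed ball or the whole of $X$, and let $a\in Y$. We say that a Borel function $u:Y\to[0,\infty)$ is \emph{$a$-regular} if
\begin{equation}\label{eq:regular}
u(q)\leq\e^{\eta}u(p)\qquad\text{whenever }p,q\in Y\text{ and }d(p,[a,q])\leq1.
\end{equation}
This is the property of the remainder that we shall propagate. It applies in particular when $d(p,q)\leq1$, so it implies that
\begin{equation}\label{eq:harnack}
u(q)\leq\e^{\eta(1+d(p,q))}u(p)\qquad\forall p,q\in Y.
\end{equation}
The rate $\eta$ allowed here is smaller than the rate $2\eta$ gained in Lemma~\ref{l:K}~\ref{K:holder}. As in \cite{U,MMV}, this lets us sum the contributions of all the coarser scales.

\begin{lemma}\label{l:summing}
If $u$ is $a$-regular on $Y$, then
\[
\int_Yu(x)\,\e^{-2\eta(a|x)_p}K_a(x,p)\wrt m(x)\leq C\,u(p)\qquad\forall p\in Y.
\]
\end{lemma}

\begin{proof}
Let $x\in Y$, and let $x'$ be the point of $[a,x]$ nearest to $p$. Then $x'\in Y$ and $d(p,x')\leq(a|x)_p+L_0$. By \eqref{eq:regular} and \eqref{eq:harnack},
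\[
u(x)\leq\e^\eta u(x')\leq C\,\e^{\eta(a|x)_p}u(p).
\]
Split the integral according to the integer part $j$ of $(a|x)_p$. By Lemma~\ref{l:K}~\ref{K:upper} and \eqref{eq:square}, it is at most
\[
C\,u(p)\sum_{0\leq j\leq d(a,p)}\e^{-\eta j}\int_XF(p_j,x)^2\wrt m(x)\leq C\,u(p).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:decomposition}]
In \eqref{eq:decomposition} the fine scales act back on the coarse ones. We therefore replace the induction on scales by a continuity argument in the size of the coefficients.

\emph{Step 1: regularity improves itself.} Let $E$ be a compact subset of a closed ball $Y$, and let $a\in Y$ and $t\geq0$. Suppose that $u$ is $a$-regular on $Y$ and that
\begin{equation}\label{eq:truncated}
u(p)=1-t\int_Eu(x)K_a(x,p)\wrt m(x)\qquad\forall p\in Y.
\end{equation}
If $p,q\in Y$ and $d(p,[a,q])\leq1$, then Lemma~\ref{l:K}~\ref{K:holder} and Lemma~\ref{l:summing} give
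\[
u(q)-u(p)=t\int_Eu(x)\bigl[K_a(x,p)-K_a(x,q)\bigr]\wrt m(x)\leq C_*t\,u(p),
\]
where $C_*$ depends only on $A$ and $\alpha$. We fix $\eps>0$ such that
\[
1+C_*\eps\leq\e^{\eta/2}\qquad\text{and}\qquad A\eps\leq1/2.
\]
If $t\leq\eps$, then $u$ satisfies \eqref{eq:regular} with $\e^{\eta/2}$ in place of $\e^\eta$. Moreover $u\leq1$ by \eqref{eq:truncated}. Since $K_a(x,a)=F(a,x)^2$, it follows that $u(a)\geq1-A\eps\geq1/2$. By \eqref{eq:harnack},
\begin{equation}\label{eq:twosided}
\tfrac12\,\e^{-1-d(a,p)}\leq u(p)\leq1\qquad\forall p\in Y.
\end{equation}

\emph{Step 2: the truncated equation.} Let $\opF_E$ be the bounded operator on $C(Y)$ given by $\opF_Ef=\int_EF(x,\cdot)f(x)\wrt m(x)$, and let $\opI$ be the identity. Whenever $\opI+t\opF_E$ is invertible, set
\[
H_t(a,\cdot)=(\opI+t\opF_E)^{-1}F(a,\cdot),\qquad r_t=H_t/F.
\]
Then $r_t(a,\cdot)$ solves \eqref{eq:truncated}, and $r_t\in C(Y\times Y)$ depends continuously on $t$. Let $\Theta$ be the set of $t\in[0,\eps]$ such that $\opI+t\opF_E$ is invertible and $r_t(a,\cdot)$ is nonnegative and $a$-regular for every $a\in Y$. Since $r_0=1$, we have $0\in\Theta$.

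For $t\in\Theta$, Step~1 shows that $r_t$ has a positive lower bound on $Y\times Y$ and satisfies \eqref{eq:regular} with the better constant $\e^{\eta/2}$. Hence $\Theta$ is open in $[0,\eps]$. Step~1 also gives $0<H_t\leq F$, so the formula
\[
(\opI+t\opF_E)^{-1}f=f-t\int_EH_t(x,\cdot)f(x)\wrt m(x)
\]
shows that the inverses are uniformly bounded for $t\in\Theta$. Thus $\opI+t\opF_E$ is invertible at every limit point of $\Theta$. Nonnegativity and \eqref{eq:regular} pass to the limit, so $\Theta$ is closed. Consequently $\eps\in\Theta$. Writing $*_E$ for composition with respect to $m|_E$, we have found a positive continuous kernel $H=H_\eps$ on $Y\times Y$ such that
\begin{equation}\label{eq:HE}
H=F-\eps H*_EF.
\end{equation}

\emph{Step 3: symmetry and removal of the truncation.} Let $E'\subseteq Y$ be compact, and suppose that the continuous kernels $H$ and $H'$ satisfy \eqref{eq:HE} and $H'=F-\eps F*_{E'}H'$, respectively. Computing $\eps^2H*_EF*_{E'}H'$ by means of each equation in turn, we find
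\begin{equation}\label{eq:resolvent}
H-H'=\eps\,(H*_{E'}H'-H*_EH').
\end{equation}
Take $E'=E$, and let $H'$ be the transpose of any continuous solution of \eqref{eq:HE}. We see that the solution is unique and symmetric. In particular it does not depend on $Y$, and defines a kernel $H^E$ on $X\times X$. By \eqref{eq:resolvent} and positivity, $H^E\geq H^{E'}$ if $E\subseteq E'$.

Define $r=\inf_EH^E/F$. This is a decreasing limit along any exhaustion of $X$ by balls, so $r$ is Borel and symmetric. The uniqueness of $H^E$ gives the required invariance. Each function $r(a,\cdot)$ is $a$-regular on $X$ and satisfies \eqref{eq:twosided}. Since $F*F$ is finite, \eqref{eq:decomposition} follows from \eqref{eq:HE} by dominated convergence.

\emph{Step 4: decay of the remainder.} Let $p\in[a,q]$, and let $N$ be the $L$-neighbourhood of $[p,q]$. In this step constants may depend on $L$. We have
\[
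c\,\chr_N(x)\leq K_a(x,q)-K_a(x,p)+C\,\e^{-2\eta(a|x)_p}K_a(x,p)\qquad\forall x\in X.
\]
For $x\notin N$ this is Lemma~\ref{l:K}~\ref{K:holder}. For $x\in N$ it follows from Lemma~\ref{l:K}~\ref{K:lower} and the inequality $(a|x)_p\leq L$. Multiply by $\eps\,r(a,x)$ and integrate. By \eqref{eq:decomposition} and Lemma~\ref{l:summing},
\[
c\,\eps\int_Nr(a,x)\wrt m(x)\leq r(a,p)-r(a,q)+C\eps\,r(a,p)\leq C\,r(a,p).
\]
Finally, \eqref{eq:regular} and \eqref{eq:harnack} give $r(a,q)\leq\e^{\eta(2+L)}r(a,x)$ for all $x\in N$, and \eqref{eq:decay} follows.
\end{proof}

\section{Characterisation of ergodicity via Brownian motion}\label{s:brownian}

We go back to a manifold $M=\Gamma\backslash X$ satisfying \ref{A} and \ref{B}, and to the kernel $F$ of Lemma~\ref{l:kernel}.

Let $s\in(0,1]$. Then $F_s=\e^{-sd}F$ is a multiplicative kernel on $(X,m)$ with parameters $A+1$ and $\alpha$. Theorem~\ref{t:green} provides a number $\eps$, independent of $s$, and a symmetric $\Gamma$-invariant kernel $P_s$. Unit balls in $X$ have volume bounded below, so parts \ref{g:lower} and \ref{g:upper} of that theorem give
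\begin{equation}\label{eq:Ps}
P_s\geq c\quad\text{where }d\leq1,\qquad P_sJ\leq C\e^{-cd}\quad\text{everywhere}.
\end{equation}
Here and below the constants do not depend on $s$. Let $\opP_s$ be the operator on functions on $M$ associated with $P_s$.

By \eqref{eq:polar} and Lemma~\ref{l:kernel}, $\opF_s1\asymp1/s$. By Schur's test, $\opF_s$ and $\opP_s$ are therefore bounded and self-adjoint on $L^2(M)$. Theorem~\ref{t:green}~\ref{g:identity} says that
\begin{equation}\label{eq:inverse}
(\opI-\opP_s)(\opI+\eps\opF_s)=\opI,
\end{equation}
both on $L^2(M)$ and on bounded functions. The kernel $P_s$ need not have integral $1$. To compensate for this we use the function $w_s=s\,(1+\eps\opF_s1)$, which satisfies
\begin{equation}\label{eq:w}
w_s\asymp1,\qquad w_s-\opP_sw_s=s.
\end{equation}
For $f\in L^2(M)$ set $Q_s(f)=\ip{w_sf}{(\opI-\opP_s)(w_sf)}$. Expanding the square below, and using \eqref{eq:w} and the symmetry of $P_s$, we obtain
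\begin{equation}\label{eq:form}
\begin{split}
Q_s(f)&=\frac12\int_M\int_XP_s(x,y)\,w_s(x)w_s(y)\,|f(x)-f(y)|^2\wrt m(y)\wrt m(x)\\
&\quad+s\int_Mw_sf^2\wrt m.
\end{split}
\end{equation}
We compare this form with
\[
D_s(f)=\|\nabla f\|_2^2+s\|f\|_2^2,\qquad f\in W^{1,2}(M),
\]
which is the quadratic form of $s+\opL$, since $M$ is complete.

\begin{lemma}\label{l:forms}
Let $s\in(0,1]$.
\begin{enumerate}[label=(\roman*)]
\item\label{f:upper} $Q_s(f)\leq CD_s(f)$ for all $f\in W^{1,2}(M)$.
\item\label{f:lower} For every $f\in L^2(M)$ there exists $\tilde f\in W^{1,2}(M)$ such that
\[
D_s(\tilde f)+\|f-\tilde f\|_2^2\leq CQ_s(f).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In \ref{f:upper} we may assume that $f\in C_c^\infty(M)$. By \eqref{eq:polar}, \eqref{eq:Ps} and \eqref{eq:w}, the double integral in \eqref{eq:form} is at most
\[
C\int_0^\infty\e^{-ct}\int_{SM}|f(\pi v)-f(\pi g_tv)|^2\wrt\Lambda(v)\wrt t.
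\]
Now $|f(\pi v)-f(\pi g_tv)|^2\leq t\int_0^t|\nabla f(\pi g_\tau v)|^2\wrt\tau$. By the invariance of $\Lambda$, the integral over $SM$ is at most $t^2\|\nabla f\|_2^2$, and \ref{f:upper} follows.

For \ref{f:lower} we smooth $f$ on $X$, so that the injectivity radius of $M$ plays no role. Set
\[
\psi(x,y)=\frac{(1-d(x,y))_+}{\int_X(1-d(x,z))_+\wrt m(z)},\qquad
\tilde f(x)=\int_X\psi(x,y)f(y)\wrt m(y).
\]
The kernel $\psi$ is $\Gamma$-invariant, bounded and uniformly Lipschitz in $x$. It vanishes where $d\geq1$ and has integral $1$ in $y$. Hence $\tilde f$ is a locally Lipschitz function on $M$ and, for almost every $x$,
\[
|\tilde f(x)-f(x)|^2+|\nabla\tilde f(x)|^2\leq C\int_{B(x,1)}|f(y)-f(x)|^2\wrt m(y),
\]
where the ball is taken in $X$. By \eqref{eq:Ps} and \eqref{eq:form}, the integral over $M$ of the right-hand side is at most $CQ_s(f)$. It remains to note that $s\|\tilde f\|_2^2\leq2s\|f\|_2^2+2\|f-\tilde f\|_2^2\leq CQ_s(f)$.
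\end{proof}

\begin{proposition}\label{p:resolvent}
For all $s\in[0,1]$ and all nonnegative $\phi\in L^2(M)$,
\[
\|\phi\|_2^2+\ip{\phi}{\opF_s\phi}\asymp\|\phi\|_2^2+\int_0^\infty\e^{-st}\ip{\phi}{\opH_t\phi}\wrt t.
\]
\end{proposition}

\begin{proof}
By monotone convergence we may assume that $s>0$. Consider the dual forms
\[
Q_s^*(\phi)=\sup_{0\neq f\in L^2}\frac{\ip{\phi}{f}^2}{Q_s(f)},\qquad
D_s^*(\phi)=\sup_{0\neq f\in W^{1,2}}\frac{\ip{\phi}{f}^2}{D_s(f)}.
\]
By the spectral theorem,
\[
D_s^*(\phi)=\ip{\phi}{(s+\opL)^{-1}\phi}=\int_0^\infty\e^{-st}\ip{\phi}{\opH_t\phi}\wrt t.
\]
By \eqref{eq:form} and \eqref{eq:inverse}, $\opI-\opP_s$ is positive definite with inverse $\opI+\eps\opF_s$. Since $\phi$ and $F_s$ are nonnegative and $w_s\asymp1$, we obtain
\begin{equation}\label{eq:Qstar}
Q_s^*(\phi)=\ip{\phi/w_s}{(\opI+\eps\opF_s)(\phi/w_s)}\asymp\|\phi\|_2^2+\ip{\phi}{\opF_s\phi}.
\end{equation}
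Lemma~\ref{l:forms}~\ref{f:upper} and \eqref{eq:Qstar} give $D_s^*(\phi)+\|\phi\|_2^2\leq CQ_s^*(\phi)$. In the other direction, Lemma~\ref{l:forms}~\ref{f:lower} gives, for all $f\in L^2(M)$,
\[
\begin{split}
|\ip{\phi}{f}|&\leq D_s^*(\phi)^{1/2}D_s(\tilde f)^{1/2}+\|\phi\|_2\|f-\tilde f\|_2\\
&\leq C\bigl(D_s^*(\phi)+\|\phi\|_2^2\bigr)^{1/2}Q_s(f)^{1/2}.
\end{split}
\]
Thus $Q_s^*(\phi)\asymp D_s^*(\phi)+\|\phi\|_2^2$, which is the assertion.
\end{proof}

A Tauberian argument turns this into a comparison of occupation times.

\begin{theorem}\label{t:occupation}
Suppose that $M$ satisfies \ref{A} and \ref{B}. Then, for all nonnegative $\phi\in L^2(M)$ and all $T\in(0,\infty]$,
\[
\|\phi\|_2^2+\int_0^T\ip{\phi}{\opA_t\phi}\wrt t
\asymp
\|\phi\|_2^2+\int_0^T\ip{\phi}{\opH_t\phi}\wrt t,
\]
with constants depending only on $n$ and $b$.
\end{theorem}

\begin{proof}
Denote the two sides by $G(T)$ and $H(T)$, respectively. Both are nondecreasing. By \eqref{eq:FA} and Proposition~\ref{p:resolvent} with $s=1/T$,
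\begin{equation}\label{eq:abel}
\int_0^\infty G(\tau T)\,\e^{-\tau}\wrt\tau\asymp\int_0^\infty H(\tau T)\,\e^{-\tau}\wrt\tau\qquad\forall T\in[1,\infty).
\end{equation}
Since $\ip{\phi}{\opH_t\phi}$ is nonincreasing in $t$, we have $H(\tau T)\leq\tau H(T)$ for $\tau\geq1$. So the right-hand side of \eqref{eq:abel} is comparable with $H(T)$. The left-hand side is at least $G(T)/\e$, whence $G(T)\leq CH(T)$ for $T\geq1$. Using this in \eqref{eq:abel}, we get
\[
cH(T)\leq G(kT)+CH(T)\int_k^\infty\tau\,\e^{-\tau}\wrt\tau\qquad\forall k,T\in[1,\infty).
\]
For a sufficiently large constant $k$, it follows that $G(kT)\geq cH(T)/2\geq cH(kT)/(2k)$. Thus $G\asymp H$ on $[k,\infty)$, and also at $\infty$ by monotone convergence. On $(0,k]$ both functions lie between $\|\phi\|_2^2$ and $(1+k)\|\phi\|_2^2$.
\end{proof}

We can now prove the characterisation announced in the introduction.

\begin{theorem}\label{t:HTS}
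Suppose that $M$ satisfies \ref{A} and \ref{B}. The following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item the geodesic flow of $M$ is ergodic for the Liouville measure;
\item the geodesic flow of $M$ is conservative for the Liouville measure;
\item Brownian motion on $M$ is recurrent.
\end{enumerate}
If these conditions fail, then the geodesic flow is completely dissipative.
\end{theorem}

\begin{proof}
Fix a nonzero nonnegative $\phi\in C_c(M)$. The time integral of the heat kernel is identically infinite if Brownian motion is recurrent, and is locally integrable otherwise \cite[Sections~4 and~5]{Gr}. So (iii) holds if and only if $\int_0^\infty\ip{\phi}{\opH_t\phi}\wrt t=\infty$. By Theorem~\ref{t:occupation}, this is equivalent to $\int_0^\infty\ip{\phi}{\opA_t\phi}\wrt t=\infty$. Now apply Proposition~\ref{p:hopf}.
\end{proof}

\begin{corollary}
Suppose that $M$ and $M'$ satisfy \ref{A} and \ref{B}.
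\begin{enumerate}[label=(\roman*)]
\item If $M$ and $M'$ are bi-Lipschitz equivalent, or are conformally equivalent surfaces, then the geodesic flow of $M$ is ergodic if and only if that of $M'$ is.
\item If $\int_1^\infty t\,m(B(x,t))^{-1}\wrt t=\infty$ for some $x\in M$, then the geodesic flow of $M$ is ergodic.
\end{enumerate}
\end{corollary}

\begin{proof}
Recurrence is equivalent to the vanishing of the capacity of compact sets \cite[Section~5]{Gr}, and the equivalences in (i) preserve this property. The condition in (ii) implies recurrence \cite[Section~7]{Gr}.
\end{proof}

To end this section, we consider the \emph{escape rate}
\[
\theta(M)=\sup\Bigl\{\sigma\in\RR:\sum_{\gamma\in\Gamma\setminus\{1\}}\frac{\e^{\sigma d(o,\gamma o)}}{J(o,\gamma o)}<\infty\Bigr\}.
\]
In the terminology of \cite{PPS}, $-\theta(M)$ is the critical exponent of the geometric potential. By Lemma~\ref{l:kernel}, the series converges together with $\sum_\gamma F_{-\sigma}(o,\gamma o)$. In particular $\theta(M)\geq0$, by \eqref{eq:series}.

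\begin{theorem}\label{t:escape}
Suppose that $M$ satisfies \ref{A} and \ref{B}. Then $\lambda_0(M)\asymp\min\{\theta(M),1\}$, with constants depending only on $n$ and $b$.
\end{theorem}

\begin{proof}
Let $\mathcal N\in(0,\infty]$ be the norm of $\opF_0$ on $L^2(M)$. The norm of an operator with a nonnegative symmetric kernel is the supremum of its quadratic form over nonnegative unit vectors. So Proposition~\ref{p:resolvent} with $s=0$ gives $1+\mathcal N\asymp1+1/\lambda_0(M)$. Since $\lambda_0(M)\leq(n-1)^2b^2/4$ \cite{Ch}, we have $\lambda_0(M)\asymp1/(1+\mathcal N)$. It is therefore enough to prove that
\begin{equation}\label{eq:theta}
\theta(M)\geq c/\mathcal N\qquad\text{and}\qquad\min\{\theta(M),1/2\}\leq C/\mathcal N.
\end{equation}

Let $a\neq p$. For $1\leq j\leq\lceil d(a,p)\rceil$, consider the open ball of radius $1/2$ centred at the point at distance $j+1$ from $a$ on the ray from $a$ through $p$. These balls are disjoint. On the $j$th one we have $d(a,\cdot)\geq j$ and, by Lemma~\ref{l:K}~\ref{K:lower}, $K_a(\cdot,p)\geq c$. Hence
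\[
(d^kF)*F\geq c_0\,\frac{d^{k+1}}{k+1}\,F\qquad\forall k\geq0,
\]
where $c_0>0$ does not depend on $k$. By induction $F^{*(k+1)}\geq(c_0d)^kF/k!$, so that
\[
F_{-\sigma}\leq\sum_{k\geq0}(\sigma/c_0)^kF^{*(k+1)}\qquad\forall\sigma>0.
\]
Thus $\opF_{-\sigma}$ is bounded on $L^2(M)$ if $0<\sigma<c_0/\mathcal N$. By \eqref{eq:series}, this proves the first inequality in \eqref{eq:theta}.

Now let $0<\sigma<\min\{\theta(M),1/2\}$. With the notation of Lemma~\ref{l:K}~\ref{K:upper}, $d(a,x)\leq d(a,p)-j+d(p_j,x)$. That lemma and \eqref{eq:margin} give
\[
\int_X\e^{\sigma d(a,x)}K_a(x,p)\wrt m(x)\leq C\sum_{j\geq0}\e^{\sigma(d(a,p)-j)}\leq\frac C\sigma\,\e^{\sigma d(a,p)}.
\]
In other words, $F_{-\sigma}*F\leq(C/\sigma)F_{-\sigma}$. The function $u=\sum_\gamma F_{-\sigma}(\gamma o,\cdot)$ on $M$ is positive, and it is finite by the choice of $\sigma$ and \eqref{eq:holder}. It satisfies $\opF_0u\leq(C/\sigma)u$, so $\mathcal N\leq C/\sigma$ by Schur's test. This proves the second inequality.
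\end{proof}

\section{Realisation of Patterson--Sullivan measures via symmetric random walks}\label{s:groups}

In this section we apply Theorem~\ref{t:green} to the counting measure on an orbit. Let $\Gamma$ be a nonelementary discrete group of isometries of a proper $\CAT$ space $X$, and let $o\in X$. We assume that the critical exponent $\delta>0$ of the series $\sum_\gamma\e^{-sd(o,\gamma o)}$ is finite. The group is of \emph{divergence type} if the series diverges at $s=\delta$. Constants may now depend on $X$, $\Gamma$ and $o$.

We use the following classical facts (see \cite{S1} and \cite[Chapter~1]{Ro}). There is a probability measure $\nu$ on $\partial X$, called a Patterson--Sullivan measure, such that
\begin{equation}\label{eq:conformal}
\frac{\mathrm{d}\gamma_*\nu}{\mathrm{d}\nu}(\xi)=\lim_{p\to\xi}\e^{-\delta(d(\gamma o,p)-d(o,p))}\qquad\forall\gamma\in\Gamma.
\end{equation}
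The shadow lemma implies that
\begin{equation}\label{eq:counting}
\#\{\gamma\in\Gamma:d(o,\gamma o)\leq T\}\leq C\e^{\delta T}\qquad\forall T\geq0.
\end{equation}
If $\Gamma$ is convex cocompact, then it is finitely generated and of divergence type. Moreover, its word length then satisfies $|\gamma|\leq C(1+d(o,\gamma o))$, and segments between orbit points stay within a bounded distance of the orbit.

\begin{theorem}\label{t:walk}
There exist $\eps>0$ and a symmetric measure $\mu$ on $\Gamma$, with full support and mass at most $1$, that satisfy \eqref{eq:exact}. The mass is $1$ if and only if $\Gamma$ is of divergence type, and in that case $\sum_\gamma\mu(\gamma)\,\gamma_*\nu=\nu$. If $\Gamma$ is convex cocompact, then $\sum_\gamma\mu(\gamma)\,\e^{c|\gamma|}<\infty$ for some $c>0$.
\end{theorem}

\begin{proof}
Let $m$ be the image of the counting measure of $\Gamma$ under $\gamma\mapsto\gamma o$, and let $F=\e^{-\delta d}$. Conditions \eqref{eq:mult} and \eqref{eq:holder} are clear. To check \eqref{eq:square}, let $x\in X$ and $t=d(x,\Gamma o)$. The ball $B(x,t+j+1)$ lies in a ball of radius $2t+j+1$ centred at an orbit point. By \eqref{eq:counting},
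\[
\int_XF(x,y)^2\wrt m(y)\leq C\sum_{j\geq0}\e^{-2\delta(t+j)}\,\e^{\delta(2t+j+1)}\leq C.
\]
So $F$ is a multiplicative kernel. Let $\eps$ and $P$ be given by Theorem~\ref{t:green}, and set $\mu(\gamma)=P(o,\gamma o)$. As $P$ is positive, symmetric and $\Gamma$-invariant, $\mu$ is symmetric and has full support. Also $\mu^{*k}(\gamma)=P^{*k}(o,\gamma o)$, which gives \eqref{eq:exact}.

The inequality $P*F\leq F$ says that
\[
\sum_\gamma\mu(\gamma)\,\e^{-\delta(d(\gamma o,p)-d(o,p))}\leq1\qquad\forall p\in X.
\]
By Fatou's lemma and \eqref{eq:conformal}, $\sum_\gamma\mu(\gamma)\,\gamma_*\nu\leq\nu$. Hence $\mu(\Gamma)\leq1$, and the two measures are equal if $\mu(\Gamma)=1$. Summing \eqref{eq:exact} over $\Gamma$ gives
\[
\sum_{k\geq1}\mu(\Gamma)^k=\eps\sum_\gamma\e^{-\delta d(o,\gamma o)},
\]
so $\mu(\Gamma)=1$ exactly when $\Gamma$ is of divergence type.

If $\Gamma$ is convex cocompact, then Theorem~\ref{t:green}~\ref{g:upper} applies to every segment $[o,\gamma o]$, with $v=1$ and a fixed $L$. Thus $\mu(\gamma)\leq2\,\e^{-(\delta+\kappa)d(o,\gamma o)}$, and the last assertion follows from \eqref{eq:counting}.
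\end{proof}

The symmetry of $\mu$ allows us once more to compare Dirichlet forms. Part (i) below does not require the subgroup to be normal, and part (ii) does not require any cocompactness.

\begin{corollary}\label{c:covers}
Let $\Gamma'$ be a subgroup of $\Gamma$, and set $\Sigma'=\sum_{\gamma\in\Gamma'}\e^{-\delta d(o,\gamma o)}$, where $\delta$ is the critical exponent of $\Gamma$.
\begin{enumerate}[label=(\roman*)]
\item If $\Gamma$ is convex cocompact, then $\Sigma'=\infty$ if and only if simple random walk on the Schreier graph $\Gamma'\backslash\Gamma$ is recurrent.
\item If $\Gamma'$ is normal in $\Gamma$ and $\Sigma'=\infty$, then every finitely generated subgroup of $\Gamma/\Gamma'$ is finite, virtually $\mathbb Z$ or virtually $\mathbb Z^2$.
\end{enumerate}
\end{corollary}

\begin{proof}
In both cases $\Gamma$ is of divergence type, so $\mu$ induces a symmetric Markov chain on $\Gamma'\backslash\Gamma$. By \eqref{eq:exact}, its expected number of returns to the base coset is $\eps\Sigma'$. Its Dirichlet form is
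\[
\frac12\sum_{\gamma\in\Gamma}\mu(\gamma)\,\|f(\cdot\,\gamma)-f\|_{\ell^2(\Gamma'\backslash\Gamma)}^2.
\]
Recall that an irreducible symmetric chain is recurrent if and only if there are finitely supported functions, equal to $1$ at a given point, of arbitrarily small energy \cite[Section~2]{W}.

In case (i), let $S$ be a finite symmetric generating set. Then
\[
\|f(\cdot\,\gamma)-f\|_{\ell^2}\leq|\gamma|\max_{\beta\in S}\|f(\cdot\,\beta)-f\|_{\ell^2}.
\]
Since $\mu$ has full support and a finite second moment, the form above is comparable with that of simple random walk. This proves (i).

In case (ii), let $G$ be a finitely generated subgroup of $\Gamma/\Gamma'$. Since $\mu$ has full support, the form above dominates a positive multiple of the energy of $f|_G$ on a Cayley graph of $G$. So simple random walk on $G$ is recurrent. By a theorem of Varopoulos (see \cite[Section~3]{W}), this happens only for the groups listed.
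\end{proof}

\begin{remark}
Let $M$ be any Riemannian cover, with nonelementary fundamental group, of a closed negatively curved manifold. By \cite[Chapter~1]{Ro}, the condition $\Sigma'=\infty$ means that the lift to $SM$ of the Bowen--Margulis measure is ergodic. By \cite{Kan}, the Schreier graph is recurrent if and only if Brownian motion on $M$ is. Theorem~\ref{t:HTS} and Corollary~\ref{c:covers} thus show that the lifts of the Liouville and Bowen--Margulis measures are ergodic on exactly the same covers, although the two measures are in general mutually singular.
\end{remark}

\begin{thebibliography}{GLLN}

\bibitem[Aa]{Aa} J.~Aaronson, \emph{An introduction to infinite ergodic theory}, Math. Surveys Monogr. 50, Amer. Math. Soc., 1997.

\bibitem[BL]{BL} W.~Ballmann and F.~Ledrappier, Discretization of positive harmonic functions on Riemannian manifolds and Martin boundary, in \emph{Actes de la Table Ronde de G\'eom\'etrie Diff\'erentielle}, S\'emin. Congr. 1, Soc. Math. France, 1996, 77--92.

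\bibitem[BH]{BH} M.~R.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Br]{Br} R.~Brooks, The fundamental group and the spectrum of the Laplacian, \emph{Comment. Math. Helv.} \textbf{56} (1981), 581--598.

\bibitem[Ch]{Ch} S.-Y.~Cheng, Eigenvalue comparison theorems and its geometric applications, \emph{Math. Z.} \textbf{143} (1975), 289--297.

\bibitem[CM]{CM} C.~Connell and R.~Muchnik, Harmonicity of quasiconformal measures and Poisson boundaries of hyperbolic spaces, \emph{Geom. Funct. Anal.} \textbf{17} (2007), 707--769.

\bibitem[DS]{DS} R.~Dougall and R.~Sharp, Anosov flows, growth rates on covers and group extensions of subshifts, \emph{Invent. Math.} \textbf{223} (2021), 445--483.

\bibitem[GLLN]{GLLN} I.~Gekhtman, N.~Lazarovich, A.~Levit and A.~Nachmias, Topology and dynamics of unimodular random hyperbolic manifolds, arXiv:2607.25065.

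\bibitem[Gr]{Gr} A.~Grigor'yan, Analytic and geometric background of recurrence and non-explosion of the Brownian motion on Riemannian manifolds, \emph{Bull. Amer. Math. Soc.} \textbf{36} (1999), 135--249.

\bibitem[Gu]{Gu} Y.~Guivarc'h, Propri\'et\'es ergodiques, en mesure infinie, de certains syst\`emes dynamiques fibr\'es, \emph{Ergodic Theory Dynam. Systems} \textbf{9} (1989), 433--453.

\bibitem[Ho]{Ho} E.~Hopf, Ergodic theory and the geodesic flow on surfaces of constant negative curvature, \emph{Bull. Amer. Math. Soc.} \textbf{77} (1971), 863--877.

\bibitem[Kai]{Kai} V.~A.~Kaimanovich, Ergodicity of harmonic invariant measures for the geodesic flow on hyperbolic spaces, \emph{J. Reine Angew. Math.} \textbf{455} (1994), 57--103.

\bibitem[Kan]{Kan} M.~Kanai, Rough isometries and the parabolicity of Riemannian manifolds, \emph{J. Math. Soc. Japan} \textbf{38} (1986), 227--238.

\bibitem[Kat]{Kat} A.~Katok, Four applications of conformal equivalence to geometry and dynamics, \emph{Ergodic Theory Dynam. Systems} \textbf{8}$^*$ (1988), 139--152.

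\bibitem[KT]{KT} P.~Kosenko and G.~Tiozzo, Singularity of harmonic measure for finitely supported random walks, arXiv:2609.19115.

\bibitem[LNP]{LNP} J.~Li, F.~Naud and W.~Pan, Kleinian Schottky groups, Patterson--Sullivan measures, and Fourier decay, with an appendix by J.~Li, \emph{Duke Math. J.} \textbf{170} (2021), 775--825.

\bibitem[LS]{LS} T.~Lyons and D.~Sullivan, Function theory, random paths and covering spaces, \emph{J. Differential Geom.} \textbf{19} (1984), 299--323.

\bibitem[MMV]{MMV} A.~Martini, S.~Meda and M.~Vallarino, Maximal characterisation of local Hardy spaces on locally doubling manifolds, arXiv:2103.03016.

\bibitem[PPS]{PPS} F.~Paulin, M.~Pollicott and B.~Schapira, \emph{Equilibrium states in negative curvature}, Ast\'erisque 373, 2015.

\bibitem[Re]{Re} M.~Rees, Checking ergodicity of some geodesic flows with infinite Gibbs measure, \emph{Ergodic Theory Dynam. Systems} \textbf{1} (1981), 107--133.

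\bibitem[Ro]{Ro} T.~Roblin, \emph{Ergodicit\'e et \'equidistribution en courbure n\'egative}, M\'em. Soc. Math. Fr. 95, 2003.

\bibitem[S1]{S1} D.~Sullivan, The density at infinity of a discrete group of hyperbolic motions, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{50} (1979), 171--202.

\bibitem[S2]{S2} D.~Sullivan, On the ergodic theory at infinity of an arbitrary discrete group of hyperbolic motions, in \emph{Riemann surfaces and related topics}, Ann. of Math. Stud. 97, Princeton Univ. Press, 1981, 465--496.

\bibitem[S3]{S3} D.~Sullivan, Related aspects of positivity in Riemannian geometry, \emph{J. Differential Geom.} \textbf{25} (1987), 327--351.

\bibitem[Ts]{Ts} M.~Tsuji, \emph{Potential theory in modern function theory}, Maruzen, 1959.

\bibitem[U]{U} A.~Uchiyama, A maximal function characterization of $H^p$ on the space of homogeneous type, \emph{Trans. Amer. Math. Soc.} \textbf{262} (1980), 579--592.

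\bibitem[W]{W} W.~Woess, \emph{Random walks on infinite graphs and groups}, Cambridge Univ. Press, 2000.

\bibitem[Y]{Y} C.~Yue, The ergodic theory of discrete isometry groups on manifolds of variable negative curvature, \emph{Trans. Amer. Math. Soc.} \textbf{348} (1996), 4965--5005.

\end{thebibliography}

\end{document}
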